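\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=violet,citecolor=violet]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention}{Notations}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\dd}{\mathfrak d}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hs}{\mathsf H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}

\title{On the negative modes of Hermitian Einstein 4-manifolds}
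\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Morse index of the Einstein--Hilbert action in the following cases.
\begin{itemize}
\item A Hermitian non-K\"ahler ALF gravitational instanton $M$ has exactly $b_2(M)$ negative modes. This gives one for the Kerr and Taub-bolt metrics and two for the Chen--Teo metrics.
\item The Page metric has exactly one negative mode and the Chen--LeBrun--Weber metric has exactly two. Both metrics are strict local minima of the Weyl functional, modulo diffeomorphisms and conformal changes.
\end{itemize}
No symmetry is imposed on the perturbations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Gross, Perry and Yaffe \cite{gpy} found in 1982 that the Euclidean Schwarzschild metric is an unstable critical point of the gravitational action. The number of unstable directions enters the phase of the semiclassical path integral, and this leads to the following problem.

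\begin{question}\label{q}
How many negative modes do the Kerr, Taub-bolt, Chen--Teo, Page and Chen--LeBrun--Weber metrics have?
\end{question}

We answer it for all of these metrics. Let $(M,h)$ be a complete 4-manifold with $Ric_h=\lambda h$. A symmetric 2-tensor is \emph{TT} if it is trace-free and divergence-free. On such tensors the second variation of the action is given by the Einstein operator $P=\nabla^*\nabla-2\mathring R$.

\begin{definition}
A \emph{negative mode} is an $L^2$ TT eigentensor of $P$ with negative eigenvalue. The \emph{index} $\ind(M,h)$ is the dimension of the span $\NN$ of the negative modes.
\end{definition}

All metrics in Question \ref{q} are Hermitian and non-K\"ahler. A \emph{gravitational instanton} is a complete non-compact Ricci-flat 4-manifold with curvature in $L^2$. By Li \cite{li2}, building on Biquard--Gauduchon \cite{bg}, a Hermitian non-K\"ahler gravitational instanton is either ALE or appears in the first four rows of Table \ref{tab}. We call the latter \emph{ALF}, a term which here includes the AF case. By LeBrun \cite{l97,l12}, the last two rows are the only compact Hermitian non-K\"ahler Einstein 4-manifolds. Our main results are the next two theorems.

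\begin{theorem}\label{main:alf}
Every Hermitian non-K\"ahler ALF gravitational instanton satisfies
$$\ind(M,h)=b_2(M).$$
\end{theorem}

\begin{theorem}\label{main:compact}
Every compact Hermitian non-K\"ahler Einstein 4-manifold satisfies
$$\ind(M,h)=b_-(M).$$
Moreover, $P$ has no eigenvalue in $[-\frac{2\lambda}3,0]$ on TT tensors.
\end{theorem}

\begin{table}[ht]
\centering
\caption{The number of negative modes.}\label{tab}
\begin{tabular}{l l c}
\hline
Metric & Complex surface & Index\\
\hline\hline
reversed Taub-NUT & $\mathbb C^2$ & 0\\
Taub-bolt & $\mathcal O_{\PP^1}(\pm1)$ & 1\\
Kerr, including Schwarzschild & $\mathbb C\times\PP^1$ & 1\\
Chen--Teo & $Bl_p(\mathbb C\times\PP^1)$ & 2\\
Page & $Bl_p\PP^2$ & 1\\
Chen--LeBrun--Weber & $Bl_{p,q}\PP^2$ & 2\\
\hline
\end{tabular}
\end{table}

We use the same K\"ahler metric and vector field as Li's study of ALE spaces \cite{li1}. There one passes to Derdzi\'nski's conformal K\"ahler metric, and the Riemannian problem becomes a problem about a holomorphic vector field, governed by its weights at the fixed points. Here we study the second variation, and such weights enter in the ALF case. The steps are as follows.
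\begin{itemize}
\item Write $h=x^{-2}g$ with $g$ K\"ahler, and let $Z$ be the holomorphic extremal vector field. A perturbation which satisfies one linear condition for each harmonic anti-self-dual form can be made $J$-anti-invariant by a change of gauge.
\item On $J$-anti-invariant tensors $\beta$ of weight $m$ under $Z$, the second variation equals
$$\int x^{-2}|\dbar\beta|^2+m\int x^{-3}|\beta|^2.$$
Hence only negative weights can be unstable. A Bochner identity shows that the first term dominates when $\beta$ is orthogonal to the $\dbar$-closed tensors (Section \ref{sec:kahler}).
\item A $\dbar$-closed tensor of negative weight can be traded for one of positive weight by a Hamiltonian change of gauge, provided that a cohomology group vanishes. In the ALF case it vanishes because Ricci-flatness forces the sum of the two weights of $Z$ to be negative at every fixed point (Section \ref{sec:weights}).
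\item These steps bound the index above by the number of harmonic anti-self-dual forms, which we compute in Section \ref{sec:harmonic}. The test tensors of Biquard--Ozuch \cite{bo} give the reverse inequality (Section \ref{sec:count}).
\end{itemize}

The proof has two further consequences.

\begin{corollary}\label{cor:sym}
In Theorems \ref{main:alf} and \ref{main:compact}, every negative mode is invariant under the identity component of the isometry group.
\end{corollary}

\begin{corollary}\label{cor:weyl}
The Page and Chen--LeBrun--Weber metrics are strict local minima of $\int|W|^2$ in the $C^\infty$ topology, modulo diffeomorphisms and conformal changes.
\end{corollary}

We now compare with earlier work. The Schwarzschild case was studied by separation of variables in \cite{gpy}. Among symmetric perturbations, one negative mode was found numerically for the Page and Taub-bolt metrics by Young \cite{young}, and for rotating black holes by Monteiro--Perry--Santos \cite{mps}. Corollary \ref{cor:sym} shows that such symmetry reductions lose no negative mode.

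The closest rigorous result is that of Biquard--Ozuch \cite{bo}, who proved that all metrics in Question \ref{q} are unstable. Our lower bound is their argument, and we include a proof for completeness. See also \cite{ozuch} for stability in the presence of a bounded Killing field. Zero modes were treated by Andersson--Araneda \cite{aa}, following the local rigidity theorem of \cite{bgl}, so the exclusion of the eigenvalue $0$ in Theorem \ref{main:compact} is not new. The new part is the upper bound on the index. As far as we know, apart from Schwarzschild, no such bound was available for any metric in Question \ref{q}.

For K\"ahler--Einstein metrics, the splitting of the second variation by type goes back to Koiso \cite{koiso}; see also \cite{dww}. The weight zero case of our formula is an infinitesimal form of Blair's formula for almost K\"ahler metrics, whose weighted version is due to Lejmi--Upmeier \cite{lu}. The argument of Section \ref{sec:weights} is in the spirit of Witten's holomorphic Morse inequalities \cite{witten}. LeBrun \cite{l15} proved that the two compact metrics minimize the Weyl functional among toric conformal classes of symplectic type. Corollary \ref{cor:weyl} needs no symmetry, but it is only local.

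We do not treat the ALE case. Its only known example is the reversed Eguchi--Hanson metric \cite{li1}, which is stable because it is hyperk\"ahler. Our method also says nothing about the following.

\begin{question}
What is the index of the non-Hermitian AF instantons of Li--Sun \cite{ls}?
\end{question}

\begin{convention}
\

\begin{itemize}
\item The orientation is that of $J$. Anti-self-dual forms are then the primitive $(1,1)$-forms.
\item $\Delta_H=dd^*+d^*d$, while $\Delta_h$ and $\Delta_g$ denote the trace of the Hessian.
\item $\delta=-\operatorname{div}_h$ on trace-free symmetric tensors. Its adjoint $\delta^*V$ is the trace-free part of $\frac12\LL_Vh$.
\item Unless a subscript is present, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(M,h)$.
\end{itemize}
\end{convention}

\section{Preliminary results}\label{sec:prelim}

From now on $(M,h,J)$ is as in Theorem \ref{main:alf} (\emph{the ALF case}, $\lambda=0$) or Theorem \ref{main:compact} (\emph{the compact case}, $\lambda>0$).

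\subsection{The K\"ahler metric}

\begin{proposition}[\cite{derd,l97,li2}]
There is a non-constant function $x>0$, proportional to $|W^+|_h^{1/3}$, such that $g=x^2h$ is K\"ahler with scalar curvature $12x$. The field $Z=\nabla_g^{1,0}x$ is holomorphic, and $K=J\nabla_gx$ is Killing for both $g$ and $h$.
\end{proposition}

Let $\omega$ be the K\"ahler form and $\Box=\frac12\Delta_g$. In terms of $g$, the Einstein equation reads
\begin{equation}\label{einstein}
Ric_g+2x^{-1}\nabla^2x=\mu g,\qquad \mu=\frac{\lambda}{x^2}-\frac{2\Box x}{x}+\frac{3|\nabla x|_g^2}{x^2}.
\end{equation}
Taking the trace gives
\begin{equation}\label{mu}
\mu=3x+\frac{\Box x}{x}=2x+\frac{\lambda}{3x^2}+\frac{|\nabla x|_g^2}{x^2}.
\end{equation}

The field $K$ vanishes at the maximum of $x$. Hence the closure of its flow is a compact torus $\TT$, which preserves $h$, $J$ and $x$. A complex tensor $T$ has \emph{weight $m\in\mathbb R$} if $\LL_{Z-\bar Z}T=mT$. Note that $Z-\bar Z=-iK$, so this is the decomposition under the characters of $\TT$. Complex conjugation changes the sign of the weight. If $T$ is covariant of weight $m$ and all its indices are barred, then
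\begin{equation}\label{lie}
\nabla^g_{Z-\bar Z}T=mT+\Hs\cdot T,
\end{equation}
where $\Hs=(x_{i\bar j})$ acts on each index as a derivation.

\subsection{The ALF end}\label{subsec:end}

In the ALF case put $r=1/x$, so that $K=-J\nabla_hr$. We use the following properties of the four explicit families; see \cite{bg,li2}. All norms are taken with respect to $h$.
\begin{enumerate}[label=(A\arabic*)]
\item At infinity $r$ is comparable to the distance from a base point, $\nabla^jr=O(r^{1-j})$, and $\nabla^jRm=O(r^{-3-j})$.
\item $|K|$ tends to a positive constant, and $\nabla K=O(r^{-2})$.
\item The large level sets of $r$ are connected, with diameter $O(r)$ and area comparable to $r^2$.
\item Every class in $H^2(M;\mathbb R)$ has a closed representative in $L^2$.
\end{enumerate}
For (A4), the cohomology of the end in degree two is either zero or spanned by the area form of the 2-sphere at infinity, which is $O(r^{-2})$.

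It follows that $\nabla_h^jJ=O(r^{-j})$, and that
\begin{equation}\label{gend}
|\nabla x|_g=O(x),\qquad|\nabla^2x|_g=O(x).
\end{equation}
In particular $g$ is complete. Moreover, there are compactly supported cut-off functions $\zeta_j$, depending only on $j^{-1}\log x$, which tend to $1$ and whose first two $g$-derivatives tend to zero uniformly.

The conformal change of scalar curvature gives $\Delta_hx=-2x^4$. Hence $-\Delta_hx^{1/2}\ge cr^{-2}x^{1/2}$, which yields the Hardy inequality $\|T/r\|\le C\|\nabla T\|$. Let $\EE$ be the space of tensors with $\nabla T$ and $T/r$ in $L^2$. Compactly supported tensors are dense in $\EE$. In the compact case $\EE$ denotes the Sobolev space $H^1$, and all decay conditions below are void.

Since the curvature tends to zero, the negative spectrum of $P$ consists of isolated eigenvalues of finite multiplicity. By Agmon's estimate, the corresponding eigentensors and their derivatives decay exponentially in the $L^2$ sense.

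\subsection{The second variation}

For trace-free symmetric $k$ define
$$Q(k)=\tfrac14\langle Pk,k\rangle-\tfrac12\|\delta k\|^2.$$
This extends to a continuous quadratic form on $\EE$. On an Einstein 4-manifold we have the standard identities \cite{besse}
\begin{equation}\label{comm}
P\delta^*=\delta^*(\Delta_H-2\lambda),\qquad\delta\delta^*=\tfrac12(\Delta_H-2\lambda)+\tfrac14dd^*.
\end{equation}
We call a vector field $V$ \emph{admissible} if $r^{j-2}\nabla^jV\in L^2$ for $j=0,1,2$. Cutting off such a field approximates $\delta^*V$ in $\EE$.

\begin{lemma}\label{lem:gauge}
Let $k$ be a finite sum of TT eigentensors of $P$ in $\EE$, and let $V$ be admissible. Then
$$Q(k+\delta^*V)\le\tfrac14\langle Pk,k\rangle.$$
In the compact case, equality holds only if $d^*V=0$.
\end{lemma}
\begin{proof}
We may assume that $V$ has compact support. The cross term vanishes, because $k$ and $Pk$ are divergence-free. Put $f=d^*V$. By \eqref{comm},
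$$Q(\delta^*V)=\tfrac14\big\langle(\Delta_H-2\lambda)V-2\delta\delta^*V,\ \delta\delta^*V\big\rangle=-\tfrac18\langle df,\delta\delta^*V\rangle=-\tfrac3{32}\big(\|df\|^2-\tfrac{4\lambda}3\|f\|^2\big).$$
This is non-positive when $\lambda=0$. In the compact case $f$ has mean zero and $M$ is not a round sphere, so the Lichnerowicz--Obata theorem applies.
\end{proof}

Put $\tilde P=P+\frac{2\lambda}3$, and let $\NN_*$ be the span of its trace-free $L^2$ eigentensors with negative eigenvalue. Define
$$Q_*(k)=\langle\tilde Pk,k\rangle-\tfrac43\|\delta k\|^2=4Q(k)+\tfrac23\|\delta k\|^2+\tfrac{2\lambda}3\|k\|^2.$$

\begin{lemma}\label{lem:star}
We have $\NN_*\subset\NN$. If $\NN_*$ is finite dimensional and $k\in\EE$ is trace-free and orthogonal to $\NN_*$, then $Q_*(k)\ge0$.
\end{lemma}
\begin{proof}
Put $\tilde\Delta=\Delta_H-\frac{4\lambda}3$. By \eqref{comm}, $\delta\tilde P=\tilde\Delta\delta$ and $\frac34\tilde\Delta=\delta\delta^*+\frac14d^*d\ge0$. Hence the elements of $\NN_*$ are divergence-free, which is the first claim.

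For the second, cut $k$ off and subtract its projection to $\NN_*$. This reduces us to the case where all derivatives of $k$ are in $L^2$. For $\epsilon>0$ let $V=\frac43(\tilde\Delta+\epsilon)^{-1}\delta k$ and $\eta=\delta^*V$. Then
$$\langle(\tilde P+\epsilon)k,\eta\rangle=\tfrac43\|\delta k\|^2,\qquad\langle(\tilde P+\epsilon)\eta,\eta\rangle=\langle(\tilde\Delta+\epsilon)V,\delta\delta^*V\rangle\le\tfrac34\|(\tilde\Delta+\epsilon)V\|^2=\tfrac43\|\delta k\|^2.$$
The tensor $k-\eta$ is orthogonal to $\NN_*$, so
$$0\le\langle(\tilde P+\epsilon)(k-\eta),k-\eta\rangle\le Q_*(k)+\epsilon\|k\|^2.$$
Let $\epsilon\to0$.
\end{proof}

\section{The second variation in the K\"ahler metric}\label{sec:kahler}

In this section and the next, connections, pointwise norms and integrals refer to $g$.

\begin{proposition}\label{prop:Q}
If $k=x^{-2}B\in\EE$ is trace-free, then
\begin{equation}\label{Qg}
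Q(k)=\int x^{-2}\Big(\tfrac14|\nabla B|^2-\tfrac12\nabla_cB_{ab}\nabla_aB_{cb}-\tfrac12\mu|B|^2\Big).
\end{equation}
\end{proposition}
\begin{proof}
Both sides are continuous on $\EE$, so we may take $B$ compactly supported. The metrics $g_\epsilon=g\exp(\epsilon B)$ all have the same volume form. Hence the difference $\Gamma$ of the Levi-Civita connections of $g_\epsilon$ and $g$ is trace-free, and
\begin{align*}
s_{g_\epsilon}&=g_\epsilon^{ab}R_{ab}-\nabla_a\nabla_bg_\epsilon^{ab}+g_\epsilon^{ab}\Gamma^c_{ad}\Gamma^d_{bc},\\
g_\epsilon^{ab}\Gamma^c_{ad}\Gamma^d_{bc}&=\epsilon^2\big(\tfrac12\nabla_cB_{ab}\nabla_aB_{cb}-\tfrac14|\nabla B|^2\big)+O(\epsilon^3).
\end{align*}
The total scalar curvature of $x^{-2}g_\epsilon$ varies in the same way as $\int(x^{-2}s_{g_\epsilon}+6x^{-4}|dx|^2_{g_\epsilon})$. After integration by parts, the terms linear in $g_\epsilon^{ab}$ have coefficient
$$x^{-2}R_{ab}-\nabla_a\nabla_bx^{-2}+6x^{-4}x_ax_b=x^{-2}\mu g_{ab},$$
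by \eqref{einstein}. So the coefficient of $\epsilon^2$ is minus the right side of \eqref{Qg}.

The same calculation for the same path of metrics, with $(g,x,\mu)$ replaced by $(h,1,\lambda)$, gives $-Q(k)$ after commuting derivatives.
\end{proof}

\subsection{Anti-invariant tensors}

A real $J$-anti-invariant symmetric tensor has the form $B=\beta+\bar\beta$ with $\beta=(\beta_{\bar a\bar b})$ symmetric. We work in unitary frames and write $\nabla'$, $\nabla''$ for the $(1,0)$ and $(0,1)$ parts of $\nabla$. Define
$$(\dd\beta)_{\bar b}=\nabla_{\bar1}\beta_{\bar2\bar b}-\nabla_{\bar2}\beta_{\bar1\bar b},\qquad(\DD\psi)_{\bar a\bar b}=\nabla_{\bar a}\nabla_{\bar b}\psi.$$
Thus $\dd\beta$ is a section of $\Lambda^{0,1}\otimes\Lambda^{0,2}$. It is the $\dbar$ of $\beta$ viewed as a $T^{1,0}$-valued $(0,1)$-form, and $\dd\DD=0$. Write $\|T\|_p^2=\int x^{-p}|T|^2$, and for $\beta$ of weight $m$ put
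$$q(\beta)=\|\dd\beta\|_2^2+m\|\beta\|_3^2.$$

\begin{proposition}\label{prop:anti}
Let $k=x^{-2}(\beta+\bar\beta)\in\EE$, where $\beta$ is a finite sum of tensors $\beta_m$ of distinct weights $m$. Then $\|\beta_m\|_3<\infty$ for $m\neq0$, and $Q(k)=\sum_mq(\beta_m)$.
\end{proposition}
\begin{proof}
By (A2), $\LL_K$ maps $\EE$ continuously to $L^2(h)$. So on tensors of weight $m\ne0$ the $\EE$-norm controls $\|\beta_m\|_3$, and we may assume that the support is compact. Sorting \eqref{Qg} by type gives
$$Q(k)=\int x^{-2}\Big(|\dd\beta|^2+\tfrac12|\nabla'\beta|^2-\tfrac12|\nabla''\beta|^2-\mu|\beta|^2\Big).$$
Distinct weights are orthogonal for this Hermitian form, so we assume that $\beta$ has weight $m$. Integration by parts, followed by \eqref{lie} and \eqref{einstein}, gives
\begin{align*}
\int x^{-2}\big(|\nabla'\beta|^2-|\nabla''\beta|^2\big)&=\int x^{-2}\big\langle Ric\cdot\beta+2x^{-1}\nabla_{Z-\bar Z}\beta,\beta\big\rangle\\
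&=\int x^{-2}\big(2\mu+2mx^{-1}\big)|\beta|^2.\qedhere
\end{align*}
\end{proof}

Let $\dd^*$ be the adjoint of $\dd$ for the norms $\|\cdot\|_3$ on the source and $\|\cdot\|_2$ on the target. The next identity is the main step in the proof of the upper bound.

\begin{proposition}\label{prop:bochner}
Let $\gamma$ be a compactly supported section of $\Lambda^{0,1}\otimes\Lambda^{0,2}$ of weight $m$, and put $D=\sum_i\nabla_i\gamma_{\bar i}$. Then
$$\|\dd^*\gamma\|_3^2+m\|\gamma\|_2^2=\int x^{-1}\Big(|\dbar\gamma|^2+\tfrac12|D|^2\Big)+3\int|\gamma|^2,$$
where $|\dbar\gamma|=|\nabla_{\bar1}\gamma_{\bar2}-\nabla_{\bar2}\gamma_{\bar1}|$.
\end{proposition}
\begin{proof}
Put $y=\log x$ and $p=\sum_iy_i\gamma_{\bar i}$. Integration by parts shows that $|\dd^*\gamma|$ is $x^3$ times the norm of the trace-free part of the matrix $\nabla_i(x^{-2}\gamma_{\bar j})$. Thus
$$\|\dd^*\gamma\|_3^2=\int x^{-1}\Big(|\nabla'\gamma-2\partial y\otimes\gamma|^2-\tfrac12|D-2p|^2\Big).$$
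Regard $\gamma$ as a $(0,1)$-form with values in $\Lambda^{0,2}\cong K_M^{-1}$, and multiply the metric of this line bundle by $x^{-1}$. Its curvature becomes $\Theta=Ric+x^{-1}\Hs-\partial y\otimes\dbar y$. The Bochner--Kodaira--Nakano identity \cite[Ch.~VII]{dem} reads
$$\int x^{-1}\big(|\dbar\gamma|^2+|D-p|^2\big)=\int x^{-1}\Big(|\nabla'\gamma-\partial y\otimes\gamma|^2+\Theta(\gamma,\gamma)-\tr\Theta\,|\gamma|^2\Big).$$
Let $I=\|\dd^*\gamma\|_3^2-\int x^{-1}(|\dbar\gamma|^2+\frac12|D|^2)$. Since $\frac12|D-2p|^2+\frac12|D|^2=|D-p|^2+|p|^2$, we obtain
$$I=\int x^{-1}\Big(\big(\tr\Theta+3|\partial y|^2\big)|\gamma|^2-\Theta(\gamma,\gamma)-|p|^2-2x^{-1}\operatorname{Re}\langle\nabla_Z\gamma,\gamma\rangle\Big).$$

By \eqref{lie},
$$2\operatorname{Re}\langle\nabla_Z\gamma,\gamma\rangle=\tfrac12(Z+\bar Z)|\gamma|^2+(m+\Box x)|\gamma|^2+\Hs(\gamma,\gamma).$$
Integrating the first term by parts, we find
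$$\int 2x^{-2}\operatorname{Re}\langle\nabla_Z\gamma,\gamma\rangle=\int x^{-1}\Big(\big(mx^{-1}+2|\partial y|^2\big)|\gamma|^2+x^{-1}\Hs(\gamma,\gamma)\Big).$$
Finally, \eqref{einstein} and \eqref{mu} give
$$\Theta(\gamma,\gamma)+|p|^2+x^{-1}\Hs(\gamma,\gamma)=\mu|\gamma|^2,\qquad\tr\Theta+|\partial y|^2=6x+x^{-1}\Box x=\mu+3x.$$
Therefore $I=\int x^{-1}(3x-mx^{-1})|\gamma|^2$, as claimed.
\end{proof}

\begin{corollary}\label{cor:gap}
Let $\beta$ have weight $m<0$, with $\|\beta\|_3$ and $\|\dd\beta\|_2$ finite. If $\beta$ is orthogonal to $\ker\dd$ for $\|\cdot\|_3$, then $q(\beta)\ge0$. In the compact case $q(\beta)>0$ unless $\beta=0$.
\end{corollary}
\begin{proof}
Consider the maximal closed extension of $\dd$ in weight $m$. Compactly supported smooth sections are dense in the domain of its adjoint. This follows from Friedrichs' lemma and the cut-offs $\zeta_j$, because $x$ is bounded above. So Proposition \ref{prop:bochner} gives
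$$\|\dd^*\gamma\|_3^2\ge\big(|m|+3\inf x^2\big)\|\gamma\|_2^2$$
on that domain. A closed operator whose adjoint is bounded below satisfies the same lower bound on the orthogonal complement of its kernel.
\end{proof}

\subsection{Invariant tensors}

\begin{proposition}[cf.\ \cite{bo}]\label{prop:inv}
Let $\alpha$ be a closed anti-self-dual form and $A=\alpha(\cdot,J\cdot)$. If $k=x^{-1}A$ lies in $\EE$, then
$$Q_*(k)=-4\int x|A|^2.$$
\end{proposition}
\begin{proof}
The tensor $A$ is trace-free and divergence-free for $g$, and $A^2=\frac14|A|^2g$. Hence $A_{ab}\nabla_aA_{cb}=\frac14\nabla_c|A|^2$. Since $\alpha$ is closed, $\nabla_iA_{j\bar l}$ is symmetric in $i,j$, which gives $\nabla_cA_{ab}\nabla_aA_{cb}=\frac12|\nabla A|^2$. Insert $B=xA$ in \eqref{Qg}. All derivatives of $A$ cancel pointwise, and with $y=\log x$ we are left with
$$4Q(k)=\int\big(\tfrac12|\nabla y|^2-2\mu\big)|A|^2.$$
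By conformal covariance, $\operatorname{div}_hk=x^4\operatorname{div}_g(x^{-3}A)=-3xA(\nabla y,\cdot)$. Thus $\|\delta k\|^2=\frac94\int|\nabla y|^2|A|^2$, while $\|k\|^2=\int x^{-2}|A|^2$. Add the three terms of $Q_*$ and use \eqref{mu}.
\end{proof}

\section{Weights at fixed points and a vanishing theorem}\label{sec:weights}

It remains to deal with the kernel of $\dd$.

\begin{proposition}\label{prop:vanish}
Let $\beta$ be smooth and symmetric of weight $m$, with $\dd\beta=0$.
\begin{enumerate}
\item In the compact case, $\beta=\DD\psi$ for a smooth function $\psi$ of weight $m$.
\item In the ALF case, assume that $m<0$ and $\|\beta\|_3<\infty$. Then there are compactly supported smooth functions $\psi_j$ of weight $m$ with $\|\DD\psi_j-\beta\|_3\to0$.
\end{enumerate}
\end{proposition}

The second part rests on the following lemma.

\begin{lemma}\label{lem:dbar}
In the ALF case, let $E$ be $T^{1,0}M$ or the trivial line bundle. Let $\sigma$ be a smooth $\dbar$-closed $E$-valued $(0,1)$-form of weight $m<0$ with $\|\sigma\|_3<\infty$. Then $\sigma=\dbar u$ for a smooth section $u$ of weight $m$ with $\|u\|_3<\infty$.
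\end{lemma}
\begin{proof}
Let $\Phi_\tau$ be the flow of $\nabla x=Z+\bar Z$. It is complete and holomorphic, and it commutes with $\TT$. On tensors of weight $m$ we have $\LL_{\nabla x}=m+2\LL_{\bar Z}$. Cartan's formula then gives
\begin{equation}\label{homotopy}
\frac d{d\tau}\big(e^{-m\tau}\Phi_\tau^*\sigma\big)=2\dbar\big(e^{-m\tau}\Phi_\tau^*\iota_{\bar Z}\sigma\big).
\end{equation}

\emph{Step 1: the end.} For $\tau\le0$ the flow maps $U=\{x<\epsilon\}$ into itself. By \eqref{gend}, it distorts the metric and the function $x$ on $U$ by a factor of at most $e^{C\epsilon|\tau|}$. For small $\epsilon$, the operator $\Phi_\tau^*$ therefore has norm at most $e^{|m\tau|/2}$ on $L^2(U,x^{-3})$. Since $m<0$, the integral
$$u=2\int_{-\infty}^0e^{-m\tau}\Phi_\tau^*\iota_{\bar Z}\sigma\,d\tau$$
converges in that space. By \eqref{homotopy}, $\dbar u=\sigma$ on $U$, so $u$ is smooth there. The complement of $U$ is compact, so it is enough to extend $u$ to $M$ as a smooth solution of weight $m$.

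\emph{Step 2: extension along the flow.} Suppose that $u$ is defined on $\{x<c\}$. For $\tau\le0$ it satisfies
$$u=e^{-m\tau}\Phi_\tau^*u+2\int_\tau^0e^{-ms}\Phi_s^*\iota_{\bar Z}\sigma\,ds.$$
This formula extends $u$ to the open set $\Omega$ of points whose backward orbit enters $\{x<c\}$. The equation $\dbar u=\sigma$ persists by \eqref{homotopy}. The set $\Omega$ contains every point of $\{x=c\}$ at which $Z\ne0$.

\emph{Step 3: extension across the zeros of $Z$.} Let $o$ be a zero of $Z$ with $x(o)=c$. Choose holomorphic coordinates centered at $o$ in which $\TT$ acts linearly, and write
$$Z=az\,\partial_z-bw\,\partial_w,\qquad a\ge-b.$$
The numbers $a$ and $-b$ are the eigenvalues of $\Hs$ at $o$. As $\lambda=0$, equation \eqref{mu} gives
\begin{equation}\label{sign}
a-b=\Box x(o)=-c^2<0.
\end{equation}
In particular $b>0$. On a small polydisc there is a solution $u_o$ of $\dbar u_o=\sigma$, and by averaging we may take it of weight $m$. Then $u-u_o$ is holomorphic of weight $m$ where it is defined.

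If $a<0$, then $\Omega$ contains a punctured neighborhood of $o$, and $u-u_o$ extends by Hartogs' theorem. If $a\ge0$, then $\Omega$ contains a smaller polydisc with $\{w=0\}$ removed, and we expand $u-u_o$ there in a Laurent series. For $j\ge0$ and $l\ge1$, the polar terms
$$z^jw^{-l},\qquad z^jw^{-l}\partial_z,\qquad z^jw^{-l}\partial_w$$
have weights $ja+lb$, $ja+lb-a$ and $ja+lb+b$. All three are positive by \eqref{sign}. Since $m<0$, none of these terms occurs, and $u$ extends smoothly across $o$.

The set $\{x=c\}$ is compact, so $u$ extends to $\{x<c'\}$ for some $c'>c$. The extensions agree with one another, since they are unique on $\Omega$ and $\Omega$ is dense near each such $o$. Hence $u$ extends to all of $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
View $\beta$ as a $\dbar$-closed $T^{1,0}$-valued form. We solve $\beta=\dbar u$. Since $\beta$ is symmetric, the $(0,1)$-form $u^\flat$ is $\dbar$-closed. We then solve $u^\flat=\dbar\psi$ and obtain $\beta=\DD\psi$.

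In the compact case $M$ is the blow-up of $\PP^2$ at one or two points. So $H^1(M,T^{1,0})=H^1(M,\mathcal O)=0$ and both equations are solvable. Averaging gives the correct weight.

In the ALF case we apply Lemma \ref{lem:dbar} twice. Then $\|\psi\|_3$ and $\|\dbar\psi\|_3$ are finite, so $\psi_j=\zeta_j\psi$ has the required property.
\end{proof}

\section{Harmonic anti-self-dual forms}\label{sec:harmonic}

Norms now refer to $h$ again. Let $\HH$ be the space of closed anti-self-dual forms in $\EE$. In the compact case $\HH$ injects into cohomology and has dimension $b_-(M)$. In the ALF case with a fibered end, $\HH$ can be computed from \cite{hhm}. The ends of most Kerr and Chen--Teo metrics are not fibered, so we argue directly.

\begin{proposition}\label{prop:H}
In the ALF case, every $\alpha\in\HH$ satisfies $|\alpha|=O(r^{-2})$ and $r\nabla\alpha\in L^2$. The natural map $\HH\to H^2(M;\mathbb R)$ is an isomorphism.
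\end{proposition}
\begin{proof}
\emph{Decay.} The Weitzenb\"ock formula and the refined Kato inequality $|\nabla\alpha|^2\ge\frac32|\nabla|\alpha||^2$ of \cite{seaman} give
$$(\Delta_h+Cr^{-3})|\alpha|^{1/2}\ge0.$$
Since $\alpha/r\in L^2$ and the volume growth is cubic, the mean value inequality shows that $|\alpha|\to0$. Using $\Delta_hx=-2x^4$, one checks that $x-x^{3/2}$ and $1+x^{1/2}$ are positive supersolutions of the same operator for large $r$. The maximum principle gives $|\alpha|^{1/2}\le C'x+\epsilon(1+x^{1/2})$ for all $\epsilon>0$. So $|\alpha|=O(r^{-2})$ and $\alpha\in L^2$. The Caccioppoli inequality then gives $r\nabla\alpha\in L^2$.

\emph{Injectivity.} The form $\LL_K\alpha=d\iota_K\alpha$ is harmonic and is the differential of an $L^2$ form, so it vanishes. Suppose that $\alpha=da$. We may take $a$ to be $\TT$-invariant. Then $f=a(K)$ satisfies $df=-\iota_K\alpha$, so $f=f_\infty+O(r^{-1})$ for a constant $f_\infty$ by (A3).

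On the end put $\theta=K^\flat/|K|^2$. Then $\iota_Kd\theta=0$ and $d\theta=O(r^{-2})$. Every 3-form $\tau$ on a large level set $\Sigma=\{r=R\}$ equals $\theta\wedge\iota_K\tau$. Since $\alpha\wedge\omega=0$ and $\iota_K\omega$ vanishes on $\Sigma$, Stokes' theorem gives
$$0=\int_\Sigma a\wedge\omega=\int_\Sigma f\,\theta\wedge\omega.$$
Here $\theta\wedge\omega$ is a volume form on $\Sigma$ whose total mass is comparable to $1$. Hence $f_\infty=0$. In the same way, after one integration by parts on $\Sigma$,
$$\int_{r\le R}\alpha\wedge\alpha=\int_\Sigma\theta\wedge(f\alpha+a\wedge df)=\int_\Sigma\big(2f\,\theta\wedge\alpha-f^2\,\theta\wedge d\theta\big)=O(R^{-1}).$$
As $\alpha$ is anti-self-dual, it vanishes.

\emph{Surjectivity.} By (A4) and the $L^2$ Hodge decomposition, every class has an $L^2$ harmonic representative. Its anti-self-dual part lies in $\HH$. Its self-dual part is $L^2$ harmonic for the complete K\"ahler metric $g$, which has positive scalar curvature. By the Bochner formula, it is a constant multiple of $\omega$. So it suffices to show that $[\omega]$ lies in the image.

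The exact form $dK^\flat$ is harmonic, because $h$ is Ricci-flat, and it is in $L^2$ by (A2). Its $\omega$-component is a non-zero multiple of $x^{-2}(\Box x-|\nabla x|_g^2/x)$, which equals $-1$ by \eqref{mu}. Thus $dK^\flat=c\,\omega+\alpha$ with $c\ne0$ and $\alpha\in\HH$.
\end{proof}

\begin{lemma}\label{lem:moser}
Let $\alpha$ be a smooth anti-self-dual form orthogonal to $\HH$. In the ALF case, assume that $\alpha$ and its derivatives decay exponentially in the $L^2$ sense. Then there is a smooth admissible vector field $V$ with $(d\iota_V\omega)^-=\alpha$. It depends on $\alpha$ linearly and $\TT$-equivariantly.
\end{lemma}
\begin{proof}
The compact case follows from Hodge theory. In the ALF case, anti-self-dual forms $\phi\in\EE$ satisfy
$$2\|d^*\phi\|^2=\|\nabla\phi\|^2-2\int W^-(\phi,\phi).$$
The last term is compact on $\EE$, by (A1) and the Hardy inequality. So this quadratic form is Fredholm, and its kernel is $\HH$. Hence there is a unique $\phi\in\EE$, orthogonal to $\HH$ in $\EE$, such that $a=d^*\phi\in L^2$ satisfies $(da)^-=\alpha$.

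We have $\nabla^*\nabla a=2d^*\alpha$. The Caccioppoli inequality, applied to $a$ and then to $\nabla a$, shows that $r\nabla a$ and $r^2\nabla^2a$ are in $L^2$. Define $V$ by $\iota_V\omega=a$. Then $V=\pm r^2Ja^\sharp$, which is admissible.
\end{proof}

\section{Counting the negative modes}\label{sec:count}

\subsection{The upper bound}

Let $\NN_0=\NN$ in the ALF case. In the compact case let $\NN_0$ be the span of the TT eigentensors with eigenvalue $\le0$. For $k\in\NN_0$, let $\alpha_k$ be the anti-self-dual form obtained by inserting $J$ in the first slot of the $J$-invariant part of $x^2k$. Define
$$\pi:\NN_0\to\HH^*,\qquad\pi(k)=\langle\alpha_k,\cdot\,\rangle.$$

\begin{proposition}\label{prop:upper}
The map $\pi$ is injective.
\end{proposition}
\begin{proof}
The kernel of $\pi$ is $\TT$-invariant. If it is non-zero, it contains some $k\ne0$ which involves only the weights $\pm m$, for one $m\le0$. We have $\langle Pk,k\rangle\le0$, with strict inequality in the ALF case.

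For any vector field $V$, the $J$-invariant trace-free part of $\LL_Vg$ corresponds to $(d\iota_V\omega)^-$, and $2x^2\delta^*V$ is the trace-free part of $\LL_Vg$. By Lemma \ref{lem:moser} there is therefore an admissible $V$, of weights $\pm m$, such that
\begin{equation}\label{gauge}
k+\delta^*V=x^{-2}(\beta+\bar\beta)
\end{equation}
is $J$-anti-invariant. We remain free to add to $V$ a Hamiltonian field $2J\nabla_gf$ with $f$ real and compactly supported. This changes $\beta$ by $2i\DD f$.

\emph{The case $m<0$.} Write $\beta=\beta_m+\beta_{-m}$. Let $\psi$ be compactly supported of weight $m$, and take $f=(\psi-\bar\psi)/2i$. Lemma \ref{lem:gauge} and Proposition \ref{prop:anti} give
\begin{equation}\label{chain}
\tfrac14\langle Pk,k\rangle\ge q(\beta_m+\DD\psi)+q(\beta_{-m}-\DD\bar\psi).
\end{equation}
The last term is non-negative, because its weight $-m$ is positive.

Decompose $\beta_m=\beta'+\beta''$ orthogonally for $\|\cdot\|_3$, with $\beta'\in\ker\dd$. Then $\dd\beta''=\dd\beta_m$, and $\beta''$ is annihilated by the formal adjoint of $\DD$. These two equations together have injective symbol. So $\beta''$ and $\beta'$ are smooth. By Proposition \ref{prop:vanish} we can choose $\psi=\psi_j$ with $\beta_m+\DD\psi_j\to\beta''$ in $\|\cdot\|_3$. This does not change $\dd\beta_m$. Hence Corollary \ref{cor:gap} gives
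$$\tfrac14\langle Pk,k\rangle\ge q(\beta'')\ge0.$$
In the ALF case this is a contradiction.

In the compact case we can arrange $\beta_m+\DD\psi=\beta''$ exactly. Both terms on the right of \eqref{chain} must then vanish, and so must their arguments. Thus $k$ is both TT and in the image of $\delta^*$, so $k=0$. This is again a contradiction.

\emph{The case $m=0$.} Now
$$\tfrac14\langle Pk,k\rangle\ge q(\beta)=\|\dd\beta\|_2^2\ge0,$$
which finishes the ALF case. In the compact case we conclude that $\dd\beta=0$. By Proposition \ref{prop:vanish}, $\beta=\DD\psi$ with $\psi$ invariant. After adding a Hamiltonian field we may assume that $\psi$ is real. Equality holds in Lemma \ref{lem:gauge}, so $d^*V=0$. By \eqref{comm}, both sides of \eqref{gauge} are then annihilated by $d^*\delta$.

We pair \eqref{gauge} with $\nabla_h^2(\psi/x)$. The trace-free part of this tensor equals that of $x^{-1}(\nabla_g^2\psi+\frac12\psi Ric_g)$, whose $J$-anti-invariant part is $x^{-1}(\beta+\bar\beta)$. The pairing therefore gives $\|\beta\|_3^2=0$. As before, $k=0$.
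\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
We have $\dim\NN_*\ge\dim\HH$.
\end{proposition}
\begin{proof}
The space $\NN_*\subset\NN_0$ is finite dimensional by Proposition \ref{prop:upper}. For $\alpha\in\HH$, the tensor $k=x^{-1}\alpha(\cdot,J\cdot)$ lies in $\EE$ by Proposition \ref{prop:H}. If $\alpha\ne0$, then $Q_*(k)<0$ by Proposition \ref{prop:inv}. By Lemma \ref{lem:star}, $k$ is not orthogonal to $\NN_*$. Hence $\HH$ injects into the dual of $\NN_*$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorems \ref{main:alf} and \ref{main:compact}]
We have $\NN_*\subset\NN\subset\NN_0$, and Propositions \ref{prop:upper} and \ref{prop:lower} give
$$\dim\HH\le\dim\NN_*\le\dim\NN_0\le\dim\HH.$$
So the three spaces coincide and have dimension $\dim\HH$. This is $b_2(M)$ in the ALF case, by Proposition \ref{prop:H}, and $b_-(M)$ in the compact case. The equality $\NN_*=\NN_0$ is the spectral gap in Theorem \ref{main:compact}.
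\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
The identity component of the isometry group preserves $W^+$, and hence $x$ and $J$. So $\pi$ is equivariant. The group acts trivially on $\HH$, because $\HH$ injects into cohomology. Since $\pi$ is injective, it acts trivially on $\NN$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
At an Einstein metric in dimension four, the second variation of $\int|W|^2$ on TT tensors is a positive multiple of $\langle P(P+\frac{2\lambda}3)k,k\rangle$; see \cite{kob,gv}. By the gap in Theorem \ref{main:compact}, it is at least $c\|k\|_{H^2}^2$ for some $c>0$.

By the conformal slice theorem \cite{fm}, every metric close to $h$ is equivalent, under a diffeomorphism and a conformal change, to $h+k$ with $k$ small and TT. The first variation of the Weyl functional vanishes at $h$, and the remainder in its second order Taylor expansion is $O(\|k\|_{C^2}\|k\|_{H^2}^2)$. So the functional is strictly larger at $h+k$ unless $k=0$.
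\end{proof}

\end{document}
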